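# TOPOLOGICAL MONSTROUS MOONSHINE

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We prove that the moonshine module is the $q$-expansion of a class in the TMF-cohomology of the classifying space of the Monster, twisted by the moonshine anomaly. At every prime, the Hopkins–Kuhn–Ravenel character of this class is given by Norton's generalized moonshine functions. The class is built by $K(2)$-local transfers from the topological Jacobi form of index $\frac12$.

## Contents

1. Definitions and main results
2. Twisted characters and $q$-expansions
3. Orbifolds and transfers
4. Free fermions and the Jacobi form $a$
5. The Leech lattice
6. The Monster

Appendix A. Natural twists and the transfer

Monstrous moonshine attaches a modular function to each element of the Monster $\mathbb M$, namely its graded trace on the moonshine module $V^\natural$ [FLM88, Bor92]. Norton's generalization attaches one to each commuting pair [Nor87, DLM00, Car12]. Commuting pairs are also the arguments of characters in elliptic cohomology [HKR00], and it has long been suspected that moonshine is the character of a class in the elliptic cohomology of the Monster; see [Gan09, Mor09]. The Segal–Stolz–Teichner conjecture [ST11] makes a precise prediction. A holomorphic vertex operator algebra of central charge $c$ with an action of $G$ should define a class of degree $2c$ in $G$-equivariant TMF, twisted by the anomaly of the action.

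For trivial $G$, theta functions of even unimodular lattices lift to TMF by a congruence of Borcherds [Hop02], and Gukov–Krushkal–Meier–Pei [GKMP25] have proposed a construction of such lifts. For the Monster, Lin [Lin22] has tested numerical consequences of the prediction that were drawn by Lin–Pei [LP23]. Johnson-Freyd [JF20] has conjectured the existence of a similar class for Conway's group.

We construct the moonshine class in Borel-equivariant TMF. Our starting point is the topological Jacobi form $a\in\pi_0\mathrm{TJF}_1$ of Bauer and Meier [BM25]. It is the Euler class of the tautological representation of the circle, and it plays the role of a complex free fermion (cf. [LY24]). We pass from free fermions to the Leech lattice, and from there to $V^\natural$, by orbifolds. The main point is that orbifolds can be performed on TMF-classes without losing the equivariance.

Two ideas come from earlier work. Ando–French [AF07] and Ganter [Gan06] expressed orbifold genera through Morava $E$-theory at height 2. Johnson-Freyd [JF19] used the orbifold relation between $V^\natural$ and the Leech lattice to transport anomalies between their symmetry groups.

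## 1. Definitions and main results

We write $e(x)=e^{2\pi ix}$, $q=e(\tau)$ and $\zeta=e(z)$.

A *twist* on a space $X$ is a map $\omega\colon X\to K(\mathbf Z,4)$. The string orientation [AHR10] turns it into a local system of invertible TMF-modules [ABG10]. This gives groups $A^{n+\omega}(X)$ for every TMF-algebra $A$, and twists add under products. For a spin bundle $W$ of rank $n$, the homotopy classes of sections of $A\wedge S^W$ are identified with $A^{n+\lambda(W)}(X)$, where $\lambda=\frac{p_1}2$.

If $A$ is $K(1)$-local, then $A^{n+\omega}(X)\cong A^n(X)$ canonically. Indeed, $K(\mathbf Z,3)$ is $K(1)$-acyclic, so both groups agree with the cohomology of the fiber of $\omega$. For even $n$, evaluation at the Tate curve therefore gives a *$q$-expansion* at each prime,
$$\mathrm{TMF}^{n+\omega}(BG)\to \big(K(\!(q)\!)^\wedge_p\big)^0(BG).$$
Every Laurent series of representations of $G$ defines an element of the target.

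By a *holomorphic* vertex operator algebra we mean a strongly rational one, $V$, that is its own only simple module. Its central charge $c$ is divisible by 8. Each automorphism $g$ of finite order has a unique simple twisted module $V(g)$ [DLM00]. We use the convention that $g$ acts on it as a scalar multiple of $e(L_0)$. We always assume that $V(g)$ has positive conformal weight for the elements $g\neq1$ under consideration. This holds for lattice algebras and for $V^\natural$.

An action of a finite $p$-group $G$ on $V$ has an *anomaly*, which is a twist $\omega_V$ on $BG$. It also has a *partition function*, defined on commuting pairs by
$$Z_V(g,h;\tau)=\eta(\tau)^{-2c}\operatorname{tr}\big(h\,q^{L_0-c/24}\mid V(g)\big).$$
The phase of this trace depends on a trivialization of $\omega_V$ over the torus. So does the phase of the Hopkins–Kuhn–Ravenel character of an $\omega_V$-twisted class. It thus makes sense to ask that the two are equal. The details are in Sections 2 and 3.

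**Definition.** An action of a finite $p$-group $G$ on $V$ is *topological* if $Z_V$ is the character of a class in $(\mathrm{TMF}^\wedge_p)^{2c+\omega_V}(BG)$.

The anomalies of the subgroups of $\mathbb M$ of prime power order are the restrictions of a single class $\omega^\natural\in H^4(B\mathbb M;\mathbf Z)$. This is the moonshine anomaly studied in [JF19].

**Theorem 1.1** (Section 6). *There is a class*
$$[V^\natural]\in \mathrm{TMF}^{48+\omega^\natural}(B\mathbb M)$$
*with the following properties at every prime $p$.*

(1) *Its $q$-expansion is $\Delta^{-2}\sum_{n\ge0}[V^\natural_n]\,q^{n-1}$.*

(2) *Its restriction to every $p$-subgroup of $\mathbb M$ has character $Z_{V^\natural}$. That is, its value on a commuting pair of elements of $p$-power order is $\Delta^{-2}$ times the generalized moonshine function of the pair.*

The proof does not compute the cohomology of $B\mathbb M$. It rests on the following general principle.

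**Theorem 1.2** (Theorem 3.3). *For a finite $p$-group $G\subset\mathrm{Aut}(V)$, whether $(V,G)$ is topological depends only on the fixed point algebra $V^G$.*

This has consequences even when the group is forgotten. Lin and Pei [LP23] predict that $12\mid k\dim V_k$ for every holomorphic $V$ of central charge $24k$.

**Corollary 1.3** (Section 4). *If $V$ is a holomorphic framed vertex operator algebra of central charge $24k$, then $4\mid k\dim V_k$.*

*Remark* 1.4. Theorem 1.1 concerns the classifying space, so it sees only commuting pairs that generate a group of prime power order. A refinement to genuine $\mathbb M$-equivariant TMF would see all pairs, and we do not construct one. We also do not claim that (1) and (2) determine the class.

## 2. Twisted characters and $q$-expansions

In this section we define the character of a twisted class and show that it suffices to construct classes $K(2)$-locally. We fix a prime $p$. The letter $N$ always denotes a power of $p$, and $G$ is a finite $p$-group with a twist $\omega$. We also regard $\omega$ as a 3-cocycle with values in $\mathbf Q_p/\mathbf Z_p\subset\mathbf C^\times$.

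### 2.1. Framed pairs

**Definition.** Let $x=(g,h)\colon\mathbf Z^2\to G$ be a commuting pair. A *framing* of $x$ is a homotopy class of trivializations of the pullback of $\omega$ to $B(\mathbf Z/N)^2$, for large $N$ and up to enlarging $N$.

Framings exist and form a torsor under $\operatorname{colim}_NH^3(B(\mathbf Z/N)^2;\mathbf Z)\cong\mathbf Q_p/\mathbf Z_p$. The sign of this isomorphism is fixed in (4.1). Framings are the same as trivializations of the cocycle over the torus $B\mathbf Z^2$. For fixed $g$, the framed pairs $(g,h,t)$ form a central extension of $C_G(g)$ [Wil08].

A factorization of $x$ through $\mathbf Z$ determines a framing, because $H^3(B\mathbf Z/N;\mathbf Z)=0$. We always frame $(1,h)$ by the second projection.

Let $\mathrm{Cl}_k(G,\omega)$ be the space of functions $Z(x,t;\tau)$ of a framed pair and a point of the upper half plane that are conjugation invariant, holomorphic, meromorphic at the cusp, and satisfy

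$$(2.1)\qquad Z(x,t+\sigma)=e(\sigma)Z(x,t),\qquad Z(x,t)|_k\gamma=Z\big((x,t)\gamma\big)\quad(\gamma\in\mathrm{SL}_2(\mathbf Z)).$$

A homomorphism $f\colon H\to G$ induces a pullback $f^*$ and a pushforward
$$f_!\colon\mathrm{Cl}_k(H,f^*\omega)\to\mathrm{Cl}_k(G,\omega),\qquad (f_!Z)(x,t)=\sum_y\frac{Z(y,t)}{|\mathrm{Aut}(y)|}.$$
Here $y$ runs over the isomorphism classes in the homotopy fiber over $x$ of the map of groupoids of commuting pairs.

### 2.2. Characters

Let $R=L_{K(2)}\mathrm{TMF}$. It is a product of homotopy fixed point spectra of Morava $E$-theories $E$ under finite groups [Beh14]. Each $E$ belongs to the universal deformation $C$ of a supersingular curve. For $p\geq5$, the groups have order prime to $p$.

Let $\mathcal F$ be the graded ring of modular forms over $\mathbf Q$ for elliptic curves with a basis of their $p$-power torsion. Using the bases $(\tau/N,1/N)$, it is the union of the rings of weakly holomorphic forms on $\Gamma(N)$ with coefficients in $\mathbf Q(e(1/N))$. It embeds into $\mathcal F_E=E_*\otimes_{\mathrm{MF}_*}\mathcal F$, which is the ring of character values of [HKR00].

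**Definition.** Let $\xi\in R^{n+\omega}(BG)$ and let $(x,t)$ be a framed pair. Pulling back along $x$ and untwisting by $t$ gives an element of $E^n(B(\mathbf Z/N)^2)$, that is, a function on $C[N]^2$. Its value at the universal basis is $\operatorname{ch}(\xi)(x,t)\in\mathcal F_E$.

We say that $\xi$ *has character* $Z\in\mathrm{Cl}_{-n/2}(G,\omega)$ if $Z$ takes values in $\mathcal F$ and $\operatorname{ch}(\xi)=Z$ for all $E$.

Characters are compatible with products and pullbacks. By ambidexterity [HL13], every homomorphism $f\colon H\to G$ also has a transfer $f_!\colon R^{n+f^*\omega}(BH)\to R^{n+\omega}(BG)$.

**Lemma 2.2.** *If $\xi$ has character $Z$, then $f_!\xi$ has character $f_!Z$.*

*Proof.* Transfers commute with $R\to E$ and with base change along $B(\mathbf Z/N)^2\to BG$. After this base change the framing trivializes the twist. The claim is then the character formula for the untwisted transfer along a map of finite groupoids [HKR00, Theorem D], [Str00], [Lur19, §7.4]. □

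**Lemma 2.3.** *The group $R^{n+\omega}(BG)$ is naturally profinite, and the classes with a given character form a closed subset.*

*Proof.* By ambidexterity, the sections over $BG$ form a dualizable $K(2)$-local $R$-module. Its smash product with a generalized Moore spectrum $F$ of type 2 lies in the thick subcategory generated by $R\wedge F$, so it has finite homotopy groups. Passing to the limit over $F$ gives the topology. Restriction to $E^*(B(\mathbf Z/N)^2)$ is continuous, and every ideal of this complete Noetherian ring is closed. □

### 2.3. From $K(2)$-local to $p$-complete classes

Put $\mathcal K_A=\pi_0L_{K(1)}(K\wedge A)$. Then $\mathcal K_{\mathrm{TMF}}$ is Katz's ring of functions of an ordinary elliptic curve together with an isomorphism of its formal group with $\widehat{\mathbf G}_m$. The rings $\mathcal K_R\subset\prod_E\mathcal K_E$ are its base changes to punctured neighborhoods of the supersingular points. We use the following facts from [Beh14, Kat73], for $A=\mathrm{TMF}$ and $A=R$.

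(K1) The ring $\mathcal K_A$ is $p$-complete and torsion free, and $B_A=L_{K(1)}(KO\wedge A)$ has homotopy $KO_*\otimes\mathcal K_A$. The spectrum $L_{K(1)}A$ is the fiber of $\psi-1$ on $B_A$, where $\psi$ is a topological generator of $\mathbf Z_p^\times/\pm1$.

(K2) For $p=2$, the ring $\mathcal K_A/2$ is a pro-Galois extension of its invariants with group $\mathbf Z_2^\times/\pm1$.

(K3) The maps from $\mathcal K_{\mathrm{TMF}}$ to $\mathbf Z(\!(q)\!)^\wedge_p$ and to $\mathcal K_R$ are injective modulo $p$.

Let $h$ generate $\mathbf Z/N$. A class $\xi\in R^n(B\mathbf Z/N)$ with $n$ even has an ordinary character value $\xi(h)\in\mathcal K_R\otimes\mathbf Q(\zeta_N)$. A form $f$ on $Y_1(N)_{\mathbf Q}$ gives an element $f(\zeta_N)\in\mathcal K_{\mathrm{TMF}}\otimes\mathbf Q(\zeta_N)$, by evaluation at the point $\zeta_N$ of $\widehat{\mathbf G}_m$.

**Lemma 2.4.** *We have $\operatorname{ch}(\xi)(1,h)=f$ if and only if $\xi(h)=f(\zeta_N)$. If $\xi$ comes from $\mathrm{TMF}^\wedge_p$, this holds if and only if the trace of $h$ on the $q$-expansion of $\xi$ is the Fourier series of $f$.*

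*Proof.* The functions on the points of exact order $N$ of $C$ over $E_0[1/p]$ form a domain $D$, finite over $E_0[1/p]$ [KM85, Ch. 5]. Both $\xi$ and $f$ define elements of $D$. The two equations compare their images in $\mathcal F_E$ and in $\mathcal K_E\otimes\mathbf Q(\zeta_N)$. Both maps are injective on $E_0[1/p]$, hence on $D$. The last claim follows from (K3). □

**Proposition 2.5.** *Let $8\mid n$ and let $\xi\in R^{n+\omega}(BG)$ have character $Z$. Suppose that $Z(1,h)=\sum_i\operatorname{tr}(h\mid U_i)q^i$ for virtual real representations $U_i$. Then $\xi$ lifts to $(\mathrm{TMF}^\wedge_p)^{n+\omega}(BG)$, and every lift has $q$-expansion $\sum_i[U_i]q^i$.*

*Proof.* By the chromatic fracture square, we must show that the image of $\xi$ in $(L_{K(1)}R)^n(BG)$ comes from $(L_{K(1)}\mathrm{TMF})^n(BG)$.

By (K1), $B_A$ is a completed free $KO$-module. Since $BG$ is $K(1)$-locally dualizable,
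$$B_A^n(BG)=RO(G)\otimes\mathcal K_A,\qquad B_A^{n-1}(BG)=KO^{-1}(BG)\otimes\mathcal K_A.$$
The second group vanishes for odd $p$. For $p=2$, the map $\psi-1$ is surjective on it by (K2) and Galois descent. So $(L_{K(1)}A)^n(BG)$ is the group of $\psi$-invariants in $RO(G)\otimes\mathcal K_A$.

Write the image of $\xi$ as $\sum_\rho[\rho]f_\rho$, with $\rho$ irreducible and $f_\rho\in\mathcal K_R$. Each $Z(1,h)\in\mathcal F$ is fixed by the stabilizer in $\mathrm{GL}_2(\mathbf Z_p)$ of the second basis point of order $N$. It is therefore a form on $Y_1(N)_{\mathbf Q}$. By Lemma 2.4 and the orthogonality relations, $f_\rho$ lies in $\mathcal K_{\mathrm{TMF}}\otimes\mathbf Q(\zeta_N)$, and its $q$-expansion is the series of multiplicities of $\rho$ in the $U_i$. By (K3), $f_\rho\in\mathcal K_{\mathrm{TMF}}$. The resulting element is $\psi$-invariant, because this can be checked in $RO(G)\otimes\mathcal K_R$.

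The claim about $q$-expansions follows from Lemma 2.4, since characters detect them. □

## 3. Orbifolds and transfers

We now prove Theorem 1.2. The input from vertex operator algebras is the following.

**Theorem 3.1** (Orbifold theory). *Let $V$ be holomorphic and let $G\subset\mathrm{Aut}(V)$ be a finite $p$-group.*

(1) *The algebra $V^G$ is strongly rational* [CM16]. *The modules $V(g)$, $g\in G$, are the simple objects of a pointed $G$-crossed braided fusion category, whose associator defines $\omega_V$. This category is compatible with subgroups, tensor products and conjugation in $\mathrm{Aut}(V)$* [Kir01, McR21, DNR21].

(2) *The multiplicity spaces of a $V^G$-module in the $V(g)$, with their projective centralizer actions, identify the modular category of $V^G$-modules with the twisted Drinfeld center $\mathcal Z(G,\omega_V)$* [Kir01, McR21, DNR21].

(3) *The characters $\chi_X$ of the simple objects $X$ are an orthonormal basis of the conjugation invariant functions on framed pairs that satisfy the first equation of (2.1). The group $\mathrm{SL}_2(\mathbf Z)$ acts on them through the modular data of the category* [Fre94, Wil08].

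(4) *The series $\operatorname{tr}(q^{L_0-c/24}\mid X)$ also transform through these modular data* [Hua08, DLN15].

We choose the sign of $\omega_V$ so that traces on twisted modules obey the first equation of (2.1). Decomposing $V(g)$ under $V^G$ gives

$$(3.2)\qquad Z_V=\eta^{-2c}\sum_X\operatorname{tr}(q^{L_0-c/24}\mid X)\,\chi_X\in\mathrm{Cl}_{-c}(G,\omega_V).$$

For actions that are not faithful, we define $\omega_V$ and $Z_V$ by pullback. The crossed braiding identifies the action of $g\in G$ on the category with conjugation by the object $V(g)$. Hence $\omega_V$ is a natural twist in the sense of Appendix A.

The invariant bilinear form makes each $V_n$ a real representation. By Proposition 2.5, *the action is topological as soon as some class in $R^{2c+\omega_V}(BG)$ has character $Z_V$*. We use this from now on.

**Theorem 3.3** (Theorem 1.2). *Let $G\subset\mathrm{Aut}(V)$ and $G'\subset\mathrm{Aut}(V')$ be finite $p$-groups with $V^G\cong V'^{G'}$. If $(V,G)$ is topological, then so is $(V',G')$.*

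*Proof.* The isomorphism gives a braided equivalence $F\colon\mathcal Z(G,\omega_V)\to\mathcal Z(G',\omega_{V'})$. By (3.2), the linear map $\Phi$ with $\Phi(\chi_X)=\chi_{FX}$ sends $Z_V$ to $Z_{V'}$.

The graph of $F$ is a Lagrangian algebra [DNO13] in
$$\mathcal Z(G,\omega_V)^{\mathrm{rev}}\boxtimes\mathcal Z(G',\omega_{V'})\simeq\mathcal Z(G\times G',\omega_{V'}-\omega_V).$$
Its character is $\sum_X\overline{\chi_X}\boxtimes\chi_{FX}$. By orthonormality, this is the integral kernel of $\Phi$.

Davydov and Simmons [DS17] show that every Lagrangian algebra in a twisted Drinfeld center is induced from a subgroup $H$ on which the twist has been trivialized. The object that is induced is the group algebra of $H$, whose character is the constant function 1. We thus obtain homomorphisms
$$G\xleftarrow{\ f\ }H\xrightarrow{\ f'\ }G'$$
and an isomorphism $f^*\omega_V\cong f'^*\omega_{V'}$ such that the kernel of $\Phi$ is $(f,f')_!1$. This says that $\Phi=f'_!f^*$.

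If $\xi$ has character $Z_V$, then $f'_!f^*\xi$ has character $Z_{V'}$ by Lemma 2.2. □

For a positive definite even lattice $L$, call an automorphism of $V_L$ *monomial* if it preserves the Cartan subalgebra $L\otimes\mathbf C\subset(V_L)_1$. The monomial automorphisms form an extension of $O(L)$ by $\mathrm{Hom}(L,\mathbf C^\times)$ [DN99].

**Corollary 3.4.** *Let $L$ and $L'$ be even unimodular lattices with $L[\frac1p]=L'[\frac1p]$, both preserved by a $p$-group $S$. If every finite $p$-group of monomial automorphisms of $V_{L'}$ over $S$ is topological, then the same holds for $V_L$.*

*Proof.* Let $M=L\cap L'$ and let $G$ be such a group for $V_L$. We may enlarge $G$ to contain the $p$-group $\mathrm{Hom}(L/M,\mathbf C^\times)$. Each element of $G$ restricts to $V_M$. The restriction extends to $V_{L'}$, because $\mathrm{Hom}(L',\mathbf C^\times)\to\mathrm{Hom}(M,\mathbf C^\times)$ is surjective. All these extensions form a $p$-group $G'$, and $V_L^G=V_{L'}^{G'}$. □

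## 4. Free fermions and the Jacobi form $a$

In this section we produce the first topological actions. Let $8\mid r$. Let $D=D_r\subset\mathbf Z^r$ be the even sublattice, put $s=(\frac12,\dots,\frac12)$, and let $D_r^+=D\cup(s+D)$. Write $s'+D$ for the other spinor coset.

The group $\Gamma=\mathrm{Spin}(2r)$ acts on $V=V_{D_r^+}$. Its maximal torus is $T=\mathbf R^r/D$, and the kernel of the action is generated by $\iota=\exp(s)$. Since $\Gamma$ is simply connected, centralizers of elements are connected and every commuting pair is conjugate into $T$.

### 4.1. The Euler class

Let $\Pi=(2\mathbf Z[\frac1p])^r$. It surjects onto the $p$-power torsion of $T$ through $\mathrm{Spin}(2)^r=(\mathbf R/2\mathbf Z)^r$. Each factor of $\Pi$ is locally cyclic, so the cocycle $\lambda$ has a unique trivialization on it up to homotopy. The sum of these trivializes $\lambda$ on $\Pi$.

Every $v=(v_1,v_2)\in\Pi^2$ therefore defines a framed pair $(\exp v,t_v)$, compatibly with $\mathrm{SL}_2(\mathbf Z)$. For fixed $v_1$, the map $v_2\mapsto t_v$ splits the central extension of Section 2.1 over $\Pi$. We abbreviate $Z(\exp v,t_v)$ to $Z(v)$.

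In terms of Chern–Simons theory [Fre95], $t_v$ is given by the connection $A=v_1dx+v_2dy$ on the trivial bundle. Indeed, each coordinate of $A$ extends to a closed form on a solid torus, where the Chern–Simons form $\frac12\langle A,dA\rangle$ of $\lambda$ vanishes. The gauge transformation law gives

$$(4.1)\qquad t_{v+m}-t_v=\tfrac12\big(\langle v_1,m_2\rangle-\langle v_2,m_1\rangle\big)\qquad\text{for }m_1,m_2\in(2\mathbf Z)^r.$$

This fixes the sign left open in Section 2.1.

For a union $X$ of cosets of $D$, put
$$\Theta_X(v)=\eta^{-3r}\sum_{\mu\in X}q^{|\mu+v_1|^2/2}\,e\big(\langle\mu+\tfrac12v_1,v_2\rangle\big).$$
The function $\Theta=\Theta_{D_r^+}$ satisfies $\Theta(v)|_{-r}\gamma=\Theta(v\gamma)$. For $m_1,m_2\in D_r^+$, it also satisfies

$$(4.2)\qquad\Theta(v+m)=\kappa(v,m)\Theta(v),\quad\kappa(v,m)=e\big(\tfrac12(\langle v_1,m_2\rangle-\langle v_2,m_1\rangle+\langle m_1,m_2\rangle)\big).$$

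We normalize the Jacobi form $a$ of [BM25, Lemma 2.5] as
$$a(\tau,z)=(\zeta^{1/2}-\zeta^{-1/2})\prod_{n\ge1}\frac{(1-q^n\zeta)(1-q^n\zeta^{-1})}{(1-q^n)^2}.$$
For $v\in\mathbf Q^2$ and $z=v_1\tau+v_2$, the Klein form $\mathfrak k(v)=e(\frac12v_1z)\,a(\tau,z)$ satisfies $\mathfrak k(v)|_{-1}\gamma=\mathfrak k(v\gamma)$. It is a unit unless $v\in\mathbf Z^2$. Translation by $m\in(2\mathbf Z)^2$ multiplies it by $e(\frac12(v_1m_2-v_2m_1))$ [KL81].

For a vector bundle $W$, let $a(W)$ be the Euler class, that is, the section $S^0\to S^W$ of $\mathrm{TMF}\wedge S^W$.

**Lemma 4.3.** *For the standard representation $W$ of $\Gamma$, and with $v^i\in\mathbf Q^2$ the coordinates of $v$,*
$$\operatorname{ch}(a(W))(v)=\prod_{i=1}^r\mathfrak k(v^i)=\Theta_{s+D}(v)-\Theta_{s'+D}(v).$$
*Moreover, $\operatorname{ch}(\xi)(x,t+\sigma)=e(\sigma)\operatorname{ch}(\xi)(x,t)$ for every twisted class $\xi$.*

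*Proof.* The second equality is the triple product formula. By multiplicativity, it suffices to prove the first for $\mathrm{Spin}(2)$. There every $v$ is $\mathrm{SL}_2(\mathbf Z)$-equivalent to one of the form $(0,v_2)$, and $\mathfrak k(0,v_2)=a(\tau,v_2)$ is a form on $Y_1(N)_{\mathbf Q}$ for large $N$.

Untwisting $K(1)$-locally gives a spin orientation of $K(\!(q)\!)^\wedge_p$ that extends the string orientation. Such an extension is unique, so it is the Witten orientation [AHR10]. Its Euler class on $\mathrm{Spin}(2)$ is $a(\tau,z)$. Now apply Lemma 2.4.

A change of framing by $\sigma$ multiplies characters by a factor that depends only on $\sigma$. Comparing (4.1) with the translation law of $\mathfrak k$ shows that this factor is $e(\sigma)$. □

### 4.2. The lattice algebra

**Lemma 4.4.** *There is a natural isomorphism $\omega_V\cong\lambda$ on the finite $p$-subgroups of $\Gamma$. Under it, $Z_V(v)=\Theta(v)$ for all $v\in\Pi^2$.*

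*Proof.* By Proposition A.1(1), the class of $\omega_V$ is $k\lambda$ for some $k\in\mathbf Z_p$. The module $V(\exp v_1)$ is the lattice module of the coset $D_r^++v_1$. For $v_1=(\frac2N,0,\dots,0)$, its weights lie in $\frac2{N^2}+\frac1N\mathbf Z$. So $\tau\mapsto\tau+N$ multiplies $Z_V(\exp v_1,1)$ by $e(2/N)$. By (2.1) and (4.1), it multiplies it by $e(2k/N)$. This holds for all $N$, so $k=1$. Proposition A.1(2) now provides the natural isomorphism.

For fixed $v_1$, both $Z_V(v_1,-)$ and $\Theta(v_1,-)$ are $\eta^{-2r}$ times the graded character of a linear lift of the projective action of $\Pi$ on $V(\exp v_1)$. Hence $Z_V=\epsilon\,\Theta$, where each $\epsilon(v_1,-)$ is a character of $\Pi$.

Call $v_1$ *generic* if $D_r^++v_1$ has a unique shortest vector. Then $\Theta(v_1,v_2)\ne0$ for all $v_2$. The generic elements are those in a dense open subset of $\mathbf R^r$, so they generate $\Pi$. For generic $v_1$, modular invariance and equations (4.1) and (4.2) give
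$$\epsilon(v_1,v_2)=\epsilon(v_2,-v_1),\qquad\epsilon(v_1,m)=1\quad\text{for }m\in(2\mathbf Z)^r.$$
Choose $N$ with $Nv_1\in(2\mathbf Z)^r$. For all generic $v_2$ we get $\epsilon(v_1,v_2)^N=\epsilon(v_2,-Nv_1)=1$. Since $\Pi$ is $p$-divisible, $\epsilon(v_1,-)=1$. For arbitrary $v_2$, the first identity now shows that $\epsilon(v_2,-)$ is trivial on generic elements. So $\epsilon=1$. □

For odd $p$ we need one more class. Let $\mathrm{TMF}_0(2)$ be TMF with a level structure given by a point of order 2, and let $\vartheta$ be the even theta function vanishing at that point. This spectrum carries the Ochanine orientation [LRS95], with coordinate
$$\operatorname{sn}(z)=a(\tau,z)\,\vartheta(0)/\vartheta(z).$$
For an oriented bundle $W$ of rank $2r$, let $u(W)$ be the section of $\mathrm{TMF}_0(2)\wedge S^{W-2r}$ dual to the Ochanine Thom class. The form $\beta=(\vartheta(0)/\eta^3)^r$ is an element of $\pi_{-2r}\mathrm{TMF}_0(2)$. Using the trace $\mathrm{TMF}_0(2)\to\mathrm{TMF}[\frac12]$ of the étale triple cover, define

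$$(4.5)\qquad y(W)=\tfrac12\big(a(W)+\operatorname{tr}(\beta\,u(W))\big).$$

**Theorem 4.6.** *Every finite $p$-subgroup $G\subset\Gamma/\langle\iota\rangle$ acts topologically on $V_{D_r^+}$. For odd $p$, the class $y(W)$ has character $Z_V$.*

*Proof.* Let $p$ be odd, so that $G$ lifts uniquely to $\Gamma$. By Lemma 4.4 it suffices to show $\operatorname{ch}(y(W))(v)=\Theta(v)$.

The class $a(W)$ is the product of $u(W)$ with the Ochanine Euler class. On $\mathrm{Spin}(2)$, the latter is the expansion of $\operatorname{sn}\circ[2]$. This is a rational function on the elliptic curve, so its character at $v$ is $\operatorname{sn}(z)$ with $z=v_1\tau+v_2$. By Lemma 4.3,
$$\operatorname{ch}(u)(v)=e(\tfrac12v_1z)\,\vartheta(z)/\vartheta(0)$$
whenever $\mathfrak k(v)\neq0$. In the remaining case $v\in(2\mathbf Z)^2$, both sides are 1. Multiplying over the coordinates and summing over the three even theta functions, we see that $\operatorname{tr}(\beta u(W))$ has character $2\Theta_D+\Theta_{s+D}+\Theta_{s'+D}$. So $y(W)$ has character $\Theta$.

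Now let $p=2$, and let $f\colon\tilde G\to G$ be the preimage of $G$ in $\Gamma$. By Lemma 4.4 we have $\lambda\cong f^*\omega_V$ on $\tilde G$. We claim that $f_!a(W)$ has character $Z_V$. There are two kinds of pairs $x=(g,h)$.

*Suppose that the lifts of $g$ and $h$ do not commute.* Then $f_!a(W)$ has character zero at $x$, by Lemma 2.2. The element $h$ normalizes the centralizer of a lift $\tilde g$, and therefore one of its maximal tori. After conjugation, this torus is $T$ and $\tilde g=\exp v_1$. Then $h$ acts by a Weyl group element $w$ with $wv_1\equiv v_1+s\pmod D$. It follows that $w$ fixes no element of $D_r^++v_1$. So $h$ moves every weight space of $V(g)$, and $Z_V(x)=0$.

*Suppose that the lifts commute.* After conjugation, the four lifts of $x$ are $\exp(v+m)$ with $m\in\{0,s\}^2$. Both $t_v$ and $t_{v+m}$ are framings of $x$, and we claim that
$$e(t_{v+m}-t_v)=\kappa(v,m).$$
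By Lemma 4.4 and (4.2), this holds if $\Theta(v)\ne0$, and in particular if $v_1$ or $v_2$ is generic. For $m=(s,0)$, both sides are characters in $v_2$, so it holds for all $v$. The case $m=(0,s)$ is symmetric, and $m=(s,s)$ follows by composition.

The character of $f_!a(W)$ at $v$ is therefore
$$\tfrac12\sum_{m\in\{0,s\}^2}\kappa(v,m)^{-1}\big(\Theta_{s+D}-\Theta_{s'+D}\big)(v+m).$$
Averaging over $m_2$ removes the coset $s'+D$. Summing over $m_1$ then gives $\Theta_{s+D}(v)+\Theta_D(v)=\Theta(v)$. □

A finite group of monomial automorphisms of $V_{D_r^+}$ over the Weyl group $W(D_r)$ lies in the image of $\mathrm{Spin}(2r,\mathbf C)$. It is conjugate into $\Gamma/\langle\iota\rangle$, so the theorem applies to it.

*Proof of Corollary 1.3.* Let $r=24k$. The fixed points of the Miyamoto involutions of a frame form a code algebra. This is the subalgebra of $2r$ free fermions fixed by a group of even sign changes containing $-1$ [DGH98, Miy04]. It is thus the fixed point algebra of a 2-subgroup of $\Gamma/\langle\iota\rangle$ in $V_{D_r^+}$.

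Write the graded dimension of $V$ as $P(j)$ with $P\in\mathbf Z[j]$. By Theorems 3.3 and 4.6, $\Delta^{-2k}P(j)$ lifts to $\mathrm{TMF}^\wedge_2$. This forces $4\mid kP(0)$ [Hop02, Proposition 4.6]. For $i\ge1$, the form $j^iE_6/E_4$ is a derivative and $E_6/E_4\equiv1\pmod{24}$, so the constant term of $j^i$ is divisible by 24. Hence $P(0)\equiv\dim V_k\pmod{24}$. □

## 5. The Leech lattice

Let $\Lambda$ be the Leech lattice. The goal of this section is the following result.

**Theorem 5.1.** *For $p\in\{2,3,5,7,13\}$, every finite $p$-group of automorphisms of $V_\Lambda$ is topological.*

We first compare $\Lambda$ with the lattices of Section 4. For a set $X$ whose cardinality is divisible by 8, we write $D_X^+\subset\mathbf R^X$.

**Lemma 5.2.** *Let $p\in\{2,3,5,7,13\}$ and let $S$ be a Sylow $p$-subgroup of $O(\Lambda)$.*

(1) *For $p=2$, there is an isometry $\Lambda[\frac12]\cong D_{24}^+[\frac12]$ that carries $S$ into $W(D_{24})$.*

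(2) *For odd $p$, there are finite $S$-sets $X$, $X'$ and an equivariant isometry $(\Lambda\oplus D_X^+)[\frac1p]\cong D_{X'}^+[\frac1p]$.*

*Proof.* Put $d=24/(p-1)$. The Leech lattice has a deep hole of type $A_{p-1}^d$ [CS99, Chs. 23–25]. The vectors from its center to its vertices are roots. They form $d$ extended Dynkin diagrams, each with $p$ nodes and sum zero. The center is thus in $\frac1p\Lambda$. Since $A_{p-1}^d$ has determinant $p^d$, we get $\Lambda[\frac1p]=A_{p-1}^d[\frac1p]$.

The stabilizer of the hole embeds into $O(\Lambda)$. For the five primes it has order
$$2^{12}|M_{24}|,\quad 2\cdot3^6|M_{12}|,\quad 5^3\cdot240,\quad7^2\cdot24,\quad13\cdot4.$$
As $|O(\Lambda)|=2^{22}\,3^9\,5^4\,7^2\cdot11\cdot13\cdot23$, we may assume that it contains $S$.

(1) The group $S$ acts by signed permutations on orthogonal roots $f_1,\dots,f_{24}$. The underlying permutations form a Sylow subgroup of $M_{24}$. This has no fixed point, so it preserves a partition into pairs $\{i,j\}$. The vectors $\frac12(f_i\pm f_j)$ are an orthonormal basis of $\Lambda[\frac12]$, permuted by $S$ up to sign.

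Negating one $f_i$, or permuting the pairs, changes an even number of signs in this basis. Exchanging $f_i$ with its partner changes one sign. Since $M_{24}$ consists of even permutations, $S\subset W(D_{24})$.

(2) Let $X_0$ be the set of the $d$ cycles and $X_1$ the set of their edges. Since $|S|$ is odd, we can orient the cycles invariantly. Write $k=\mathbf Z[\frac1p]$. The inclusion $A_{p-1}\oplus\langle p\rangle\subset\mathbf Z^p$ gives
$$\Lambda[\tfrac1p]\oplus\big(\langle p\rangle\otimes k^{X_0}\big)\cong k^{X_1}.$$

We claim that $\langle p\rangle\otimes k^{X_0}\cong k^{X_0}$. Decompose by the central idempotents of $k[S]$. On each nontrivial summand, the center of $k[S]$ acts through a cyclotomic ring containing $k[\zeta_p]$. Multiplication by a Gauss sum scales the form there by $p$.

The invariant summand is $\langle1\rangle^\alpha\oplus\langle p\rangle^\beta$, where $\alpha$ and $\beta$ count the orbits whose size is an even and an odd power of $p$. Scaling by $p$ exchanges $\alpha$ and $\beta$. For $p=5,13$ we have $\alpha-\beta\equiv d\equiv0\pmod2$, and $\langle p\rangle^2\cong\langle1\rangle^2$ over $k$. For $p=3,7$ we have $\alpha-\beta\equiv d\equiv0\pmod4$, and $\langle p\rangle^4\cong\langle1\rangle^4$ over $k$. This proves the claim.

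Add the same positive number of fixed points to $X_0$ and $X_1$, so that the cardinalities of the resulting sets $X$ and $X'$ are divisible by 8. Then $\Lambda[\frac1p]\oplus k^X\cong k^{X'}$. Passing to even sublattices, we see that $(\Lambda\oplus D_X^+)[\frac1p]$ is one of the two even unimodular overlattices of $D_{X'}[\frac1p]$. The reflection in a fixed coordinate exchanges these two. □

For odd $p$ we must remove the auxiliary lattice $D_X^+$. We do so by integrating over a product of 2-spheres.

**Proposition 5.3.** *Let $p$ be odd, let a finite $p$-group $G$ act on $V$, and let $X$ be a $G$-set of cardinality $m$ divisible by 8. Let $G_N=\mu_N^X\rtimes G$ act on $V$ through $G$, and on $V_{D_X^+}$ through its representation $W=\mathbf C^X$. If $(V\otimes V_{D_X^+},G_N)$ is topological for all $N$, then so is $(V,G)$.*

*Proof.* Let $\hat G=U(1)^X\rtimes G$. By hypothesis and Theorem 4.6, for each $N$ there are sections of the twisted spectrum $\Sigma^{2c}R_{\omega_V}\wedge S^W$ over $BG_N$ with character $Z_V\cdot\operatorname{ch}y(W)$. By Lemma 2.3, they form an inverse system of nonempty compact sets. The map $\operatorname{colim}BG_N\to B\hat G$ has $p$-adically acyclic fiber. So there is a section $\xi$ over $B\hat G$ with this character on every $G_N$.

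Let $Y=(S^2)^X$. The frame bundles of the factors define a map $Y_{hG}\to B\hat G$ over $BG$, under which $W$ pulls back to $TY$. Let $\int_Y$ denote pullback along this map, followed by the Gysin map to $BG$.

On a single fiber, $\int_Ya(W)=\chi(Y)=2^m$. Also $\int_Yu(W)$ is the Ochanine genus of $Y$, which vanishes because $Y$ bounds. So $\int_Yy(W)\in R^0(BG)$ restricts to $2^{m-1}$ at a point and is a unit. It therefore suffices to prove

$$(5.4)\qquad\operatorname{ch}\Big(\int_Y\xi\Big)=Z_V\cdot\operatorname{ch}\Big(\int_Yy(W)\Big).$$

Fix a framed pair $(x,t)$ in $G$, and pull everything back along $x\colon A=(\mathbf Z/N)^2\to G$. Pass to $E$-theory. Remove the twists by $t$ and by a complex Thom class of $W$, and tensor with $\mathcal F_E$ over $E^*(BA)$. Put
$$\delta=\xi-Z_V(x,t)\,y(W).$$
Since the Gysin map is $E^*(BA)$-linear, it suffices to show that $\delta$ vanishes on $Y_{hA}$.

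For a proper subgroup $A'\subset A$ we have $E^*(BA')\otimes_{E^*(BA)}\mathcal F_E=0$. We may thus restrict to $Y^A\times BA$. The map from this space to $B\hat G$ factors through $BT'\times BA$, where $T'$ is the torus $(U(1)^X)^A$.

On $BT'\times BA$, the class $\delta$ is a power series on a power of the formal group of $C$. Its coefficients lie in a finitely generated $E_*$-submodule of $\mathcal F_E$. Its values at torsion points are characters of pairs over $x$ in the groups $G_{N'}$, and these vanish by the choice of $\xi$. By Weierstrass preparation, applied to one variable at a time, $\delta=0$. □

*Proof of Theorem 5.1.* As $\Lambda$ has no roots, every automorphism of $V_\Lambda$ is monomial. After conjugation, the given group $G$ lies over $S$. For $p=2$, combine Lemma 5.2(1), Corollary 3.4 and Theorem 4.6.

For odd $p$, take $X$ from Lemma 5.2(2). The groups $G_N$ act on $V_\Lambda\otimes V_{D_X^+}=V_{\Lambda\oplus D_X^+}$ by monomial automorphisms over $S$. They are topological by Corollary 3.4 and Theorem 4.6. Now apply Proposition 5.3. □

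## 6. The Monster

We treat the Sylow subgroups of $\mathbb M$ one at a time and then assemble the results. The group-theoretic facts used here are in [ATLAS].

**Proposition 6.1.** *For every prime $p$, a Sylow $p$-subgroup $P\subset\mathbb M$ acts topologically on $V^\natural$.*

*Proof.* Suppose first that $p\in\{2,3,5,7,13\}$. Then $V^\natural$ is the cyclic orbifold of $V_\Lambda$ by a lift $g$ of a fixed-point-free isometry of order $p$ [FLM88, CLS18, ALY18]. Thus
$$U=V_\Lambda^{\,g}\cong(V^\natural)^{g^\natural},$$
where $g^\natural$ lies in the class $p\mathrm B$. The centralizer of such an element contains a Sylow $p$-subgroup, so we may assume that $g^\natural$ is central in $P$.

The simple $U$-modules are simple currents. They form the group $(\mathbf Z/p)^2$ with the quadratic form $ij/p$ [EMS20]. Its two isotropic lines correspond to the extensions $V^\natural$ and $V_\Lambda$. The group $P/\langle g^\natural\rangle$ acts on $U$ and preserves the first line, hence also the second. So its elements extend to automorphisms of $V_\Lambda$ [Shi04]. All these extensions form a $p$-group $G$ containing $g$, and $V_\Lambda^G\cong(V^\natural)^P$. We conclude by Theorems 5.1 and 3.3.

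For the other primes, $p\ge11$ and $P$ is elementary abelian of rank at most 2. If $P\neq1$, its normalizer contains an element that acts on it as a scalar $k$ with $k^2\ne1$. This element acts on $H^4(BP;\mathbf Z)=\mathrm{Sym}^2P^*$ by $k^{\pm2}$ and fixes the anomaly. So the anomaly vanishes, and we choose a trivialization.

Let $\mathcal E$ be the universal elliptic curve. By (2.1), $Z_{V^\natural}$ is now a form of weight $-24$ over $\mathbf C$ on the finite flat cover $\mathrm{Hom}(P^*,\mathcal E)$ of $\mathcal M_{\mathrm{ell}}$. Over the Tate curve, the ring of functions on this cover is
$$\prod_{g\in P}\ \bigoplus_{\chi\in P^*}\mathbf Z(\!(q)\!)\cdot q^{\langle\chi,g\rangle}\chi,\qquad\text{where }\chi(g)=e(\langle\chi,g\rangle).$$
The coefficient of $\chi$ in $Z_{V^\natural}(g,-)$ is $\Delta^{-2}$ times the graded dimension of an eigenspace of $V^\natural(g)$. It thus has integer coefficients. By the $q$-expansion principle [Kat73], the form is defined over $\mathbf Z$.

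It therefore gives elements of the groups $E^{48}(BP)$ that are invariant under the finite groups of Section 2.2. These have order prime to $p$, so we obtain a class in $R^{48}(BP)$. It has character $Z_{V^\natural}$ by construction and the last part of Lemma 4.3. □

*Proof of Theorem 1.1.* Apply Proposition A.1 to the finite group $\mathbb M$ at each prime. It gives a twist $\omega^\natural$ on $B\mathbb M$, together with natural identifications of its restrictions to $p$-subgroups with their anomalies.

Fix $p$, and let $\xi\in(\mathrm{TMF}^\wedge_p)^{48+\omega^\natural}(BP)$ have character $Z_{V^\natural}$. The class $\operatorname{tr}_P^{\mathbb M}(1)$ is a unit, because its restriction to a point is the index $[\mathbb M:P]$. Put
$$\xi_p=\operatorname{tr}_P^{\mathbb M}(1)^{-1}\operatorname{tr}_P^{\mathbb M}(\xi).$$
The partition function is invariant under conjugation in $\mathbb M$. By the double coset formula and Lemma 2.2, the character of $\operatorname{tr}_P^{\mathbb M}(\xi)$ at a framed pair $(x,t)$ is $|(\mathbb M/P)^x|\cdot Z_{V^\natural}(x,t)$. So $\xi_p$ has property (2). It has property (1) by Proposition 2.5, because $q$-expansions at $p$ are detected on $P$.

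It remains to glue. The fiber of $\mathrm{TMF}\to\prod_p\mathrm{TMF}^\wedge_p$ is rational, so its twisted cohomology on $B\mathbb M$ is that of a point. We therefore only need an element of $\pi_{-48}\mathrm{TMF}$ that lifts the restrictions of all the $\xi_p$ to the base point. Each of these restrictions has modular form $(j-744)/\Delta^2$. The kernel and cokernel of $\pi_*\mathrm{TMF}\to\mathrm{MF}_*$ have bounded exponent, so such an element exists. □

## Appendix A. Natural twists and the transfer

Orbifold theory defines anomalies on $p$-subgroups only. In this appendix we show how to compare them with twists defined on an ambient compact Lie group $\Gamma$, which may be finite.

**Definition.** A *natural twist* $\delta$ assigns a twist $\delta_G$ to every finite $p$-subgroup $G\subset\Gamma$. To every $\gamma\in\Gamma$ with $\gamma G\gamma^{-1}\subset G'$, it assigns a homotopy class of isomorphisms $\delta_G\cong c_\gamma^*\delta_{G'}$. These must be compatible with composition. For $\gamma\in G=G'$, the isomorphism must be the one induced by the standard homotopy $Bc_\gamma\simeq\mathrm{id}$.

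A twist on $B\Gamma$ gives a natural twist, and so does the difference of two natural twists.

**Proposition A.1.** *Let $\delta$ be a natural twist.*

(1) *The classes $[\delta_G]$ are the restrictions of one class in $H^4(B\Gamma;\mathbf Z_p)$.*

(2) *If they all vanish, then there are trivializations of the $\delta_G$ that are compatible, up to homotopy, with inclusions and conjugations.*

*Proof.* Let $T$ be a maximal torus, and let $H$ be the preimage in $N_\Gamma(T)$ of a Sylow $p$-subgroup of $N_\Gamma(T)/T$. The Euler characteristic of $Y=\Gamma/H$ is prime to $p$.

The quotient of $T$ by its $p$-power torsion is uniquely $p$-divisible. Hence $H=U\rtimes H_\infty$ as an abstract group, where $U\subset T$ is uniquely $p$-divisible and $H_\infty$ is an increasing union of finite $p$-groups $H_k$. Every finite $p$-subgroup of $H$ is $U$-conjugate into $H_\infty$. Moreover, $H^4(BH;\mathbf Z_p)=\lim_kH^4(BH_k;\mathbf Z)$.

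(1) The classes $[\delta_{H_k}]$ define a class on $BH$. It restricts to $[\delta_K]$ on every finite $p$-subgroup $K\subset H$. Consider its Becker–Gottlieb transfer to $B\Gamma$. By Feshbach's double coset formula [Fes79], the restriction of this transfer to $G$ is
$$\sum_\sigma(-1)^{\dim\sigma}\operatorname{tr}_{G_\sigma}^G[\delta_{G_\sigma}]=\chi(Y)\,[\delta_G].$$
Here $\sigma$ runs over the orbits of cells of a $G$-triangulation of $Y$. Now divide by $\chi(Y)$.

(2) Let $I(G)$ be the set of homotopy classes of trivializations of $\delta_G$. It is a torsor under the finite $p$-group $H^3(BG;\mathbf Z)$. Conjugation by elements of $G$ acts trivially on it. The centralizer of $G$ acts by translations, so every $p$-divisible subgroup of the centralizer acts trivially.

Choose $\phi\in\lim_kI(H_k)$, which is a limit of nonempty finite sets. Conjugating into $H_\infty$ defines an element of $I(K)$ for every finite $p$-subgroup $K\subset H$. This element does not depend on the conjugation. Indeed, let $K\subset H_\infty$, and suppose that $hu$ conjugates $K$ into $H_\infty$, with $h\in H_\infty$ and $u\in U$. Then $u$ lies in the $p$-divisible group $U^K$, while $h$ lies in some $H_k$ and so fixes $\phi$.

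Transport along $\gamma$ now gives an element $\phi_y\in I(K)$ for every point $y=\gamma H$ and every finite $p$-group $K$ fixing $y$. It is locally constant on $Y^K$. This is because the components of $Y^K$ are orbits of the identity component of $C_\Gamma(K)$, which is divisible.

For a finite $p$-subgroup $G\subset\Gamma$, choose any $\psi\in I(G)$ and put
$$\bar\phi_G=\psi+\chi(Y)^{-1}\sum_\sigma(-1)^{\dim\sigma}\operatorname{tr}_{G_\sigma}^G\big(\phi_\sigma-\psi|_{G_\sigma}\big).$$
This is independent of $\psi$, since $\sum_\sigma(-1)^{\dim\sigma}[G:G_\sigma]=\chi(Y)$. It is also independent of the triangulation. The transfer term is constant on each component of an orbit type stratum of $Y/G$, and the signs over such a component add up to its compactly supported Euler characteristic.

The elements $\bar\phi_G$ are compatible with conjugation by construction. They are compatible with restriction to subgroups by the Mackey formula. □
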